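\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\def\RR{\mathbb R}
\def\W{\mathcal W}
\def\K{\mathcal K}
\def\Q{\mathcal Q}
\def\ro{\mathring{\rm Ric}}
\def\rad{\varrho}
\def\sg{\mathsf g}
\begin{document}

\title{On Bach-Flat Metrics on the $4$-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the standard smooth $4$-sphere carries infinitely many Bach-flat conformal structures. They are obtained by grafting a small Kerr instanton into a conformally flat manifold with large fundamental group, and then tuning the conformally flat structure until the last obstruction vanishes.
\end{abstract}

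\section{Introduction}

The basic variational problem of $4$-dimensional conformal geometry goes back to Bach \cite{bach}. It concerns the conformally invariant functional
$$\W(g)=\int_M|W_g|^2d\mu_g ,$$
where $W$ is the Weyl curvature.

\begin{defn}
A Riemannian metric on a compact $4$-manifold is {\em Bach-flat} if it is a critical point of $\W$.
\end{defn}

The round metric minimizes $\W$ on $S^4$, and the first uniqueness question of the subject is therefore:
\begin{quote}
{\sl Is every Bach-flat metric on $S^4$ conformal to a round one?}
\end{quote}
We will show that the answer is no.

\subsection{Sources of Bach-Flat Metrics}

We normalize $|W|$ so that the Gauss--Bonnet formula reads
\begin{equation}\label{gb}
\W(g)=8\pi^2\chi(M)+\int_M\Big(\frac{|\ro|^2}{2}-\frac{s^2}{24}\Big)d\mu .
\end{equation}
The classical Bach-flat metrics are the Einstein metrics, the self-dual and anti-self-dual metrics, and certain extremal K\"ahler metrics \cite{besse,derd,lebbach}. None of these has produced anything new on $S^4$. The sphere is not K\"ahler, and a half-conformally-flat metric on it is conformally flat by the signature formula, hence standard \cite{kuiper}. Many new compact Einstein $4$-manifolds have recently been found \cite{ozuch,lisun}, but the torus-invariant Einstein metrics on $S^4$ are round \cite{brla}.

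Other results also point toward uniqueness. Chang, Qing and Yang \cite{cqy} proved a gap theorem for Bach-flat metrics on $S^4$ with positive Yamabe constant and small energy. The obvious gluing constructions, by connected sums, meet an obstruction \cite{gv,mm}. To our knowledge, no Bach-flat conformal structure on $S^4$ other than the standard one has been found before.

\subsection{The Main Result}

\begin{main}\label{able}
The standard smooth $4$-sphere carries a sequence of smooth Bach-flat metrics $g_j$ with
$$\W(g_j)<16\pi^2\qquad\mbox{and}\qquad \lim_{j\to\infty}\W(g_j)=16\pi^2 .$$
Their Yamabe constants are negative, and none of them is conformal to an Einstein metric.
\end{main}

\begin{cor}
The Weyl functional of $S^4$ has infinitely many critical values. In particular, $S^4$ carries infinitely many inequivalent Bach-flat conformal structures.
\end{cor}

The theorem leaves open the uniqueness question for Einstein metrics on $S^4$, and that for Bach-flat metrics of positive Yamabe constant.

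\subsection{Strategy of the Proof}

Our plan is adapted from LeBrun and Maskit \cite{lm}. They start with a conformally flat orbifold built from a Kleinian group, and kill its fundamental group by grafting in explicit plugs. They then deform the conformally flat structure, and use the intermediate value theorem to solve one remaining scalar equation.

We start with a flat circle bundle $X$ over a closed hyperbolic $3$-manifold. It is conformally flat, and the length $L$ of its fibers is a free parameter. We arrange that surgery on a certain closed geodesic, of length about $\ell\ll1$, turns $X$ into $S^4$. Our plug is a Kerr instanton, which performs this surgery. The Bach equation can then be solved up to a single obstruction, the derivative of a function $F(L)$. We will find that
\begin{equation}\label{shape}
F(L)\approx \mbox{const}+\ell^3\Big(\kappa L^2+\frac{1}{2\pi L}\log\frac1L\Big),
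\end{equation}
where $\kappa>0$ is at our disposal. The first term comes from a slight tilt of the geodesic toward the fibers. The second comes from the interaction of the plug with itself around the fiber. Their competition produces a critical point.

Several other ingredients are borrowed. Taubes \cite{taubes} used products of hyperbolic knot complements with circles to build anti-self-dual metrics. Estimates uniform in a long Dehn filling go back to Anderson \cite{anderson}. Periodic arrays of black holes were found by Myers and Korotkin--Nicolai \cite{myers,kn}, and appear as bubbles in \cite{ozuch}; see \cite{lisun} for other gluings of instantons. Our recognition of $S^4$ follows Pao and Montesinos \cite{pao,mont}.

\medskip\noindent{\bf Conventions.}
The construction depends on an integer $j\to\infty$, a constant $\kappa>0$, and a parameter $L\in[L_1,L_0]$. The number $L_0$ is fixed in Proposition \ref{decomp}, while $\kappa$ and $L_1$ are chosen at the very end. The symbol $C_0$ denotes {\em absolute} constants, independent of $j$, $L$, $L_1$ and $\kappa$ once $j$ is large. Constants $C$, and those implicit in $O$ and $o$, may depend on $L_1$ and $\kappa$. We write $\Delta=\mathrm{div}\,\nabla$.

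Variations of a conformal class are trace-free symmetric endomorphisms $h$, and other symmetric tensors are taken modulo multiples of the metric. We write $\K Z$ for the variation generated by a vector field $Z$, and $DW$ for the linearized Weyl tensor. Both $\K$ and $\|DWh\|_{L^2}$ are conformally invariant.

\section{The Conformally Flat Manifold $X$}

\subsection{A Sequence of Kleinian Groups}

Let $\mathsf K$ be the closure of the $3$-braid $(\mathsf s_1\mathsf s_2^{-1})^4$, let $\mathsf A$ be its axis, and let $E$ be the exterior of $\mathsf K\cup\mathsf A$. The braid is pseudo-Anosov, so $E$ is hyperbolic. If $\mu,\lambda$ and $\mu_A,\lambda_A$ are the meridians and longitudes, then $\lambda=3\mu_A$ and $\lambda_A=3\mu$ in $H_1(E)$.

The link has two useful symmetries. The quarter turn about $\mathsf A$ acts on the cusp of $\mathsf K$ as translation by $\lambda/4$. Since the cyclic braid word is a palindrome, there is also a half turn which acts by $-1$ on both peripheral groups.

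Filling $E$ along $\mu_A-n\lambda_A$ gives the exterior $E_n$ of a knot in $S^3$, with meridian $\mu$, and $\lambda=9n\mu$ in $H_1(E_n)$. Set
$$\gamma=\mu+2j\lambda,\qquad \sigma=4j\gamma+\lambda=4j\mu+b\lambda,\qquad b=8j^2+1,$$
and let $N$ be the filling of $E_n$ along $\sigma$. Its core is $\gamma$, and $H_1(N)$ is cyclic of order $p=4j+9nb$. We take $n=\lfloor\nu b^2\rfloor$ for a constant $\nu>0$.

By Thurston's Dehn filling theorem \cite{thurston,nz}, $N$ is hyperbolic for large $j$, with volume less than that of $E$. The two cores are geodesics. They have disjoint tubular neighborhoods of radius $O(\log j)$, whose complement converges to a compact core of $E$. The logarithmic holonomy $\mathsf u$ of the first peripheral group satisfies $\mathsf u(\sigma)=2\pi i$, and $\mathsf u(\lambda)/\mathsf u(\mu)$ tends to the cusp shape, which is not real. Writing $\mathsf u(\gamma)=\pm\ell+i\theta$, we see that $\theta\to0$ and that $b^2\ell$ has a positive limit. Likewise the other core has length comparable to $n^{-2}$, and so to $\ell^2$. We choose $\nu$ so that
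\begin{equation}\label{kappa}
p^{-2}=(\kappa+o(1))\,\ell^3 .
\end{equation}

Now let $t$ be the class of the circle in $E_n\times S^1$, and put
$$\tilde\lambda=\lambda+t,\qquad\tilde\gamma=\mu+2j\tilde\lambda,\qquad\tilde\sigma=4j\tilde\gamma+\tilde\lambda .$$
Let $X$ be obtained from $E_n\times S^1$ by gluing in $D^2\times T^2$ with meridian $\tilde\sigma$. It is a circle bundle over $N$. The cohomology class with periods $L$ on $t$ and $-bL/p$ on $\mu$ vanishes on $\tilde\sigma$, and its period on $\tilde\gamma$ is
$$\phi=-L/p .$$
It is therefore represented by a flat connection form $dz$ on $X$. The metric $g_X=g_N+dz^2$ is locally isometric to $H^3\times\RR$, and so is conformally flat. Over the tube about $\gamma$,
$$g_X=dr^2+\sinh^2r\,d\psi^2+\cosh^2r\,dx^2+dz^2,$$
with the identifications $z\mapsto z+L$ and $(\psi,x,z)\mapsto(\psi+\theta,x+\ell,z+\phi)$. We call $\{r\le1\}$ the {\em unit tube}, both in $N$ and in $X$.

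The two symmetries extend to isometries of $N$. They act on $H_1(N)$ by $+1$ and $-1$, so they lift to $X$. Since $\sigma/4\equiv\lambda/4$ modulo the peripheral lattice, the lifts can be chosen to act on the tube by
$$\psi\mapsto\psi+\pi/2\qquad\mbox{and}\qquad(\psi,x,z)\mapsto(-\psi,-x,-z).$$
They generate a finite group $G$. {\em From now on, all tensors and vector fields are $G$-invariant}, unless we say otherwise.

\subsection{Recovering the Sphere}

Let $M$ be obtained from $X$ by surgery on a circle of class $\tilde\gamma$ in the core torus $\{r=0\}$. The framing is the one for which the curves $\tilde\gamma$ on nearby tori come to bound disks.

\begin{lem}\label{sphere}
$M$ is diffeomorphic to the standard $S^4$.
\end{lem}
\begin{proof}
Let $\Pi$ be the lattice spanned by $\mu$ and $\tilde\lambda$. The corresponding $2$-torus $T$ acts freely on $\partial(E_n\times S^1)$, with quotient a circle. Given a basis $v,w$ of $\Pi$, take the product of $T$ with an annulus, and divide the inner boundary of the annulus into two arcs. Collapse the circle $v$ over one arc and the circle $w$ over the other. Attaching this piece to $E_n\times S^1$ gives a closed manifold $M(v,w)$, and clearly $M(v,w)\cong M(w,v)$.

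The preimage of a neighborhood of the second arc is $S^2\times D^2$. Collapsing $v$ there instead would replace it by $B^3\times S^1$. So $M(v,w)$ is obtained from the filling along $v$ by surgery on the circle $w$ of the core torus. In particular $M=M(\tilde\sigma,\tilde\gamma)$. Adding $v$ to $w$ changes the framing by the generator of $\pi_1(SO(3))$, so $M(v,w+2v)\cong M(v,w)$. Hence
$$M\cong M(\tilde\lambda,\tilde\gamma)\cong M(\tilde\lambda,\mu).$$
The filling along $\mu$ is $S^3\times S^1$, in which $\tilde\lambda$ generates $\pi_1$. Such a circle is isotopic to the $S^1$ factor, and surgery on it gives $S^4$ for either framing.
\end{proof}

\subsection{Deformation Theory}

Set $\Lambda=|\log\ell|^2$. Long tubes create small eigenvalues on $1$-forms (compare \cite{dm}), but here they are only logarithmically small.

\begin{lem}\label{forms}
For any $1$-form $A$ on $N$, there is a function $f$ with
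$$\|A-df\|_{L^2}\le C\Lambda\|dA\|_{L^2}.$$
If $A$ is supported in the unit tube, the factor $\Lambda$ may be omitted.
\end{lem}
\begin{proof}
The radius-one tube about either core is uniformly bi-Lipschitz to a flat solid torus, which has convex boundary and bounded diameter. There the Bochner formula gives a uniform spectral gap for the Hodge Laplacian on $1$-forms. With relative boundary conditions there is no kernel, which proves the last assertion. With absolute boundary conditions the kernel is spanned by $dx$.

Thus $A=df+k\,dx+A'$ on each radius-one tube, with $k$ constant and $\|A'\|\le C\|dA\|$. Choose a radius in $[1/2,1]$ at which the restriction of $A'$ obeys the same bound. From there outward, redefine $f$ so that $A'=A_1d\psi+A_2dx$. Then $\partial_rA_1$ and $\partial_rA_2$ are components of $dA$. The weights of $A_i^2$ in $\|A'\|^2$ and of $(\partial_rA_i)^2$ in $\|dA\|^2$ are $\coth r$ or $\tanh r$. So $\|A'\|\le CR\|dA\|$ on the whole tube, of radius $R=O(|\log\ell|)$.

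On the compact core of $E$, write $A=df_0+a+A_0'$ with $\|A'_0\|\le C\|dA\|$, where $a$ lies in a fixed space of closed forms representing $H^1(E;\RR)$. On each overlapping collar, the classes of $a$ and $k\,dx$ differ by $O(R\|dA\|)$, and $dx$ vanishes on the filling slope. The directions of the two slopes converge to those of $\lambda$ and $\lambda_A$, which span $H_1(E;\RR)$. Hence $a=O(R\|dA\|)$, and so $k\,dx$ has norm $O(R^{3/2}\|dA\|)$ on each tube. After adjusting constants, the three functions agree on the collars up to $O(R\|dA\|)$ in $H^1$, and we patch them together.
\end{proof}

Let $e$ be the trace-free part of $dz^2$. This parallel tensor changes $L$.

\begin{prop}\label{decomp}
There is an absolute $L_0>0$ such that, for $L\le L_0$, every $h$ on $X$ can be written as
$$h=\K Z+c\,e+h_1+h_2,$$
where $c\in\RR$, $h_2=A\cdot dz$ with $A$ pulled back from $N$, and
$$\|h_1\|_{H^2}\le C_0\|DWh\|_{L^2},\qquad \|h_2\|_{H^2}\le C\Lambda\|DWh\|_{L^2}.$$
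The factor $\Lambda$ may be omitted if $h$ is supported in the unit tube. Moreover, every vector field $Z$ on $X$ satisfies $\|Z\|_{H^1}\le C\|\K Z\|_{L^2}$.
\end{prop}
\begin{proof}
We may treat separately the average of $h$ over the fibers and the remainder. If the average is zero, write $h=\K Z+h_1$ with $\K^*h_1=0$. The operator $DW\oplus\K\K^*$ has injective symbol, so $\|h_1\|_{H^2}\le C_0(\|DWh\|+\|h_1\|)$. Wirtinger's inequality gives $\|h_1\|\le L\|\nabla h_1\|$, so the last term is absorbed for small $L$.

A fiber-invariant $h$ has the form $k+2A\cdot dz$, with $k$ and $A$ on $N$. Up to constants, the two orthogonal parts of $DWh$ are $D\ro(k)$ and the symmetrized derivative of the divergence-free form $*dA$. Modulo a Lie derivative, $k=ug_N+k'$ with $k'$ transverse and traceless. Then
$$2D\ro(k)=-(\nabla^2u)^\circ+(\nabla^*\nabla-2)k',$$
and the two terms are orthogonal. Koiso's identity \cite{koiso} gives $\nabla^*\nabla\ge3$ on such $k'$. Also $\|(\nabla^2u)^\circ\|^2=\frac23\|\Delta u\|^2+2\|\nabla u\|^2$. The volume of $N$ is bounded, so its first eigenvalue is bounded below \cite{schoen}. Hence $k'$ and $u-\bar u$ are controlled in $H^2$, while the mean $\bar u$ contributes a multiple of $e$.

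Bochner's formula on $N$ gives $\|dA\|_{H^1}\le C\|DWh\|$. Since $df\cdot dz$ is a Lie derivative, Lemma \ref{forms} and elliptic regularity yield $h_2$.

Finally, Bochner's formula on $X$ bounds $\nabla Z$ and the horizontal part of $Z$ by $\K Z$. The function $dz(Z)$ is odd under an element of $G$. It therefore has mean zero, and is bounded by its gradient.
\end{proof}

\section{Gravitational Instantons}

\subsection{The Kerr Metrics}

Let $\mathbb F$ be the quotient of flat $\RR\times\RR^3$ by the screw motion $(\tau,y)\mapsto(\tau+\beta,R_\theta y)$, where $R_\theta$ rotates the $(y_1,y_2)$-plane through the angle $\theta$. The group $G$ acts on $\mathbb F$ by $R_{\pi/2}$ and $(\tau,y_1,y_2,y_3)\mapsto(-\tau,y_1,-y_2,-y_3)$.

For small $\theta$ there is a Riemannian Kerr metric on $\RR^2\times S^2$ asymptotic to $\mathbb F$ \cite{gh}. It is Ricci-flat, has $\W=16\pi^2$, and is invariant under $G$, rotations $R$, and translations of $\tau$. Topologically, it is the result of surgery on the circle $y=0$, in which the orbits of the screw flow come to bound disks. It depends smoothly on $\theta$, and for $\theta=0$ it is the Schwarzschild metric
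$$V^2d\tau^2+V^{-2}dr^2+r^2g_{S^2},\qquad V^2=1-2m/r .$$
Its mass is $m=m_1(\theta)\beta$, with $m_1(0)=1/8\pi$. After a conformal change, on $|y|\ge\beta/2$ it takes the form
\begin{equation}\label{kerr}
g_K=d\tau^2+dy^2-\frac{4m}{|y|}d\tau^2+k_2,\qquad \nabla^ik_2=O(\beta^2|y|^{-2-i}).
\end{equation}

On such ends we use the conformal metric $\hat g=|y|^{-2}g$, extended smoothly inward. Its unit balls have local covers of uniformly bounded geometry, so the usual elliptic estimates hold with uniform constants. We write $\|\cdot\|_k$ for the $H^k$ norm of $\hat g$, and take adjoints with respect to $\hat g$.

\begin{lem}\label{shell}
On each shell $\{\rho\le|y|\le2\rho\}$ of $\mathbb F$ with $\rho\geq\beta$, we have $\|Z\|_1\le C_0\|\K Z\|_0$. This remains true for all sufficiently $C^1$-close metrics.
\end{lem}
\begin{proof}
Scale so that $\rho=1$, and lift to the region $|\tau|\le10$ of the universal cover. By the conformal Korn inequality \cite{dain}, $Z$ is within $C_0\|\K Z\|$ of a conformal Killing field. Also, $Z$ is invariant under $G$ and under a screw motion with translation length in $[1,2]$. Such screw motions form a compact set, so it suffices to show that no non-zero conformal Killing field has these symmetries.

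A field commuting with $R_{\pi/2}$ lies in $\mathfrak{so}(3,1)\oplus\mathfrak{so}(2)$, and commutes with every rotation $R$. Ours therefore commutes with a translation of $\tau$. It is then a combination of $\partial_\tau$, $\partial_{y_3}$ and the generator of $R$, all of which are reversed by $G$.
\end{proof}

\subsection{A Vanishing Theorem}

For any metric $g$, let $Q(h)$ be the quadratic term in the expansion of $\W(ge^h)$, and put
$$\Q(h)=Q(h)+\|\K\K^*h\|_0^2 .$$
The operator $\mathcal L$ of $\Q$ is strongly elliptic of order four. The next proof combines classical facts about Schwarzschild perturbations \cite{rw} with ideas from the rigidity theory of Hermitian instantons \cite{bgl,nilsson,aa}.

\begin{thm}\label{sesame}
On the Schwarzschild instanton, $\Q(h)>0$ for every non-zero $G$-invariant $h$ with $\|h\|_2<\infty$.
\end{thm}
\begin{proof}
The condition $\|h\|_2<\infty$ says that $r^{-2}h$, $r^{-1}\nabla h$ and $\nabla^2h$ are square-integrable for the Ricci-flat metric $g$. The Laplacian maps the functions of this class onto $L^2$. For non-zero Fourier modes in $\tau$ this holds because $-\Delta$ is bounded below by a positive constant. For the zero mode it is the usual theory of asymptotically Euclidean $3$-manifolds \cite{bartnik}, at growth rate $1/2$. So there is a $u$ of this class for which $h'=h+ug$ has $Ds(h')=0$. By (\ref{gb}), conformal invariance and density,
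$$Q(h)=\frac12\int|D\mathrm{Ric}(h')|^2d\mu\ \ge0 .$$

Suppose now that $\Q(h)=0$. Then $\K^*h=0$, $D\mathrm{Ric}(h')=0$ and $\mathcal Lh=0$, so $\|h\|_k<\infty$ for all $k$. We may assume that $h$ is a single real Fourier mode in $\tau$. If the mode is non-zero, then $h$ and $h'$ decay faster than any power of $r$, by repeated use of Wirtinger's inequality. If it is zero, then $\nabla^ih'=O(r^{1/2-i})$. It suffices to show that $h=\K Z$ with $\|Z\|_1<\infty$, since then $\|h\|_0^2=\langle\K^*h,Z\rangle=0$.

We work modulo $\epsilon^2$ with the Ricci-flat metric $g_\epsilon=g+\epsilon h'$, and fix either orientation. The metric $\tilde g=r^{-2}g$ is a K\"ahler product of a disk with the unit $2$-sphere, and its scalar curvature $\tilde s$ is a positive multiple of $1/r$. For the metric $r^{-2}g_\epsilon$, the tensor $\mathsf w=rW_+$ satisfies \cite{lebharm}
$$\nabla^*\nabla\mathsf w+\frac{\tilde s}2\mathsf w-\frac6r\,\mathsf w\circ\mathsf w+\frac2r|\mathsf w|^2I=0 .$$
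Let $\varpi$ be its top eigenform, and let $\epsilon\Psi$ be the trace-free part of $\mathsf w$ on $\varpi^\perp$. Since $\nabla\varpi=O(\epsilon)$, projecting the equation gives
$$\nabla^*\nabla\Psi+\tfrac32\tilde s\,\Psi=0 .$$
On each sphere, $\Psi$ is a section of a line bundle of degree $\pm4$, on which $\nabla^*\nabla\ge2$. So the root mean square $P(r)$ of $\Psi$ over the orbits $S^1\times S^2$ satisfies $\tilde\Delta P\ge2P$ wherever it is positive. Now $P=O(r^{3/2})$, while
$$\tilde\Delta r^{7/4}=\Big(\frac{21}{16}+\frac{7m}{8r}\Big)r^{7/4}<2r^{7/4}.$$
The maximum principle gives $\Psi=0$.

Thus $W_+(g_\epsilon)$ has a double eigenvalue. By Derdzi\'nski's theorem \cite{derd}, $|W_+|^{2/3}g_\epsilon$ is K\"ahler, and the Hamiltonian field $\xi+\epsilon\dot\xi$ of its scalar curvature is a Killing field of $g_\epsilon$. The proof of that theorem only manipulates local identities and divides by $|W_+|$, so it is valid modulo $\epsilon^2$. Here $\xi$ is a non-zero multiple of $\partial_\tau$, and $L_\xi h'=-L_{\dot\xi}g$. For a non-zero mode, this exhibits $h'$ as a Lie derivative of $g$ along a rapidly decreasing field, as required.

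For the zero mode, split $h'$ into its even and odd parts under $\tau\mapsto-\tau$. For the even part $|W_+|=|W_-|$, so $|W_+|^{2/3}g_\epsilon$ is K\"ahler for both orientations. It is therefore a product of a disk and a sphere. The Killing property says that the variation of the Gauss curvature of the sphere is a constant plus a first spherical harmonic. But such a variation is always orthogonal to the first harmonics, so the sphere stays round. By Birkhoff's theorem $g_\epsilon$ is a Schwarzschild metric, and so is homothetic to $g$.

The odd part is $V^2d\tau\cdot A$, for a smooth $1$-form $A$. On a slice of constant $\tau$, the equation says that $V^3{*dA}=df$, and hence $\mathrm{div}(V^{-3}\nabla f)=0$. The function $f$ is constant on the horizon and is $O(r^{1/2})$. Its spherical mean is constant, because $dA$ has no flux through the spheres. Each higher harmonic vanishes on the horizon, so by the maximum principle it cannot decay unless it is zero. A solution of its radial equation which does not decay grows at least linearly. Hence $f$ is constant, $A$ is exact, and the odd part is a Lie derivative.

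So $h=\K Z$ in this case too. By averaging, we may take $Z$ to be $G$-invariant. Summing Lemma \ref{shell} over dyadic shells gives $\|Z\|_1<\infty$.
\end{proof}

\section{Approximate Solutions}

\subsection{The Grafted Metrics}

Define $\beta$, $\omega$ and new coordinates $\tau,\zeta,\alpha$ on the tube by
$$\beta e^{i\omega}=\ell+i\phi,\qquad x+iz=e^{i\omega}(\tau+i\zeta),\qquad\sin\alpha=\tanh r .$$
By (\ref{kappa}), $\omega=O(\ell^{1/2})$. The metric $g_X$ is conformal to
$$g_*=d\tau^2+\sg+\sin^2\alpha\,(d\zeta^2-dz^2),\qquad \sg=d\alpha^2+\sin^2\alpha\,d\psi^2+\cos^2\alpha\,d\zeta^2 .$$
Here $\sg$ has constant curvature $1$, and the last term of $g_*$ is $O(\omega\alpha^2)$. Let $y$ be normal coordinates for $\sg$ at $\alpha=\zeta=0$. Near the circle $y=0$, the coordinates $(\tau,y)$ identify $X$ with $\mathbb F$, and the coefficients of $g_*$ are even functions of $y$.

For a product $d\tau^2+\sg'$, we have $|W|^2=\frac12|\ro(\sg')|^2$. The variation $-4U\,d\tau^2$ of $d\tau^2+\sg$ is equivalent to the variation $4U\sg$, for which
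\begin{equation}\label{lin}
D\ro=-2(\nabla^2U)^\circ .
\end{equation}
If $U$ is harmonic, this variation solves the linearized Bach equation. Indeed, for any compactly supported variation of $\sg$, the Bianchi identity gives
\begin{equation}\label{parts}
\int\langle\nabla^2U,D\ro\rangle=-\frac16\int\langle\nabla U,\nabla Ds\rangle=0 .
\end{equation}

We take $U(\alpha,\zeta)$ to be the solution of $\Delta_{\sg}U=-4\pi\delta_0$ on $\{\alpha\le\pi/4\}$ which vanishes on the boundary and has period $L\cos\omega$ in $\zeta$. It descends to $X$. Near the origin,
$$U=\cot|y|+U_0+H,$$
where $U_0$ is a constant, and $H=O(|y|^2)$ is harmonic. Now $U$ is the sum of the translates of the Dirichlet Green's function of the infinite cylinder. The latter is $\cot|y|$ plus a smooth function near its pole, and decays exponentially. Hence
\begin{equation}\label{green}
\Big|U_0-\frac2L\log\frac1L\Big|\le\frac{C_0}L,\qquad |\nabla^iU|\le\frac{C_0}{L}\ \mbox{ for $\alpha\ge\frac\pi8$ and $i\le4$}.
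\end{equation}

The constant $U_0$ changes the length of the circle seen by the plug. Put
$$\tau'=(1-4mU_0)^{1/2}\tau,\qquad\beta'=(1-4mU_0)^{1/2}\beta,\qquad m'=m_1(\theta)\beta',$$
and determine $m=(1+o(1))\ell/8\pi$ by requiring that $m\,d\tau^2=m'd\tau'^2$. Let $g_K$ be the Kerr metric (\ref{kerr}) with data $\tau',\beta',\theta$. Let $g_*'$ be the conformally flat metric obtained by writing $\tau'$ for $\tau$ in $g_*$. Fix a cut-off function $\eta$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. On $|y|\le1/2$, with $\zeta$ unwrapped, define the one-plug model
$$g^{(1)}=g_K+\eta\Big(\frac{|y|}\ell\Big)\Big[g_*'-d\tau'^2-dy^2-4m\Big(\cot|y|-\frac1{|y|}\Big)d\tau^2\Big].$$
Away from the plug, we want to use instead
$$g^{\rm out}=g_*-4m\,\eta_0U\,d\tau^2,$$
where $\eta_0(\alpha)$ is $1$ for $\alpha\le\pi/8$, and $0$ for $\alpha$ near $\pi/4$ or larger. Fix a small $r_0<L_1/10$. For $2\ell\le|y|\le3r_0$ we have
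$$g^{\rm out}+k_2=g^{(1)}+v,\qquad v=-4mH\,d\tau^2+O(\ell\omega|y|^2).$$
We therefore set
$$g_L=g^{(1)}+\eta\big(|y|/\ell^{1/3}\big)\,v\qquad\mbox{for }|y|\le r_0 .$$
We cut off $k_2$ between $r_0$ and $2r_0$, and then continue by $g^{\rm out}$. This defines a $G$-invariant conformal class on $M$, equal to $[g_X]$ outside the unit tube.

Let $\rad$ equal $|y|$ for $2\ell\le|y|\le r_0$, and be comparable to $\ell$ on the {\em core} $|y|\le2\ell$. Let $\hat g$ be a representative of $[g_L]$ which is $\rad^{-2}g_L$ for $|y|\le r_0$, and $\cosh^2r\,g^{\rm out}$ for $|y|\ge2r_0$. Outside the unit tube it is just $g_X$. We rescale $g_X$ itself in the same way, and use $\|\cdot\|_k$ on both $M$ and $X$.

Pointwise estimates will now refer to $\hat g$, and hold with all derivatives. Put $u=\ell/\rad$. On the neck $2\ell\le|y|\le r_0$, the volume measure is comparable to $u\,d\rad/\rad$. Every unit ball of $M$ has volume at least $\ell^2/C$, so
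\begin{equation}\label{sob}
\|h\|_{C^k}\le C\ell^{-1}\|h\|_{k+3}.
\end{equation}

\begin{lem}\label{error}
The gradient of $\W$ at $g_L$ is $B=mf+B'$, where $\|B'\|_k=O(\ell^2)$ and $f$ is supported in $\pi/8\le\alpha\le\pi/4$. Moreover, $\|f\|_k=O(\ell^{1/2})$ and $\|f\|^2_{L^2(X)}\le C_0\ell/L$. For every $1$-form $A$ pulled back from $N$,
$$|\langle f,A\cdot dz\rangle|\le C\ell\,\|A\|_{L^2(X)} .$$
\end{lem}
\begin{proof}
On the core, $g_L=g_K+O(\ell^2)$. On the neck, expand the Bach tensor of $g^{(1)}$ about $g_*'$. The term linear in $m\cot|y|\,d\tau^2$ is $O(\omega u\rad^2)$, by (\ref{parts}). The other terms are $O(u^2)$. They would cancel if $g'_*$ were flat and $\cot|y|$ were $1/|y|$, because $g_K$ is Bach-flat. So they are $O(u^2\rad^2)=O(\ell^2)$.

The tensor $v$ adds $O(\ell^2+\ell\omega\rad)$, except where it is cut off. There it adds $O(\ell^{5/3})$ on a set of volume $O(\ell^{2/3})$. All these errors have norm $O(\ell^2)$.

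The rest of the unit tube has volume $O(\ell)$. There the gradient is $mf+O(\ell^2+\ell\omega)$, where $f$ is obtained by applying the linearized operator of $d\tau^2+\sg$ to $-4\eta_0U\,d\tau^2$. By (\ref{green}), $|f|\le C_0/L$, on a set of volume at most $C_0\ell L$. The tensor $f$ is invariant under $\tau\mapsto-\tau$ and $\zeta\mapsto-\zeta$. So the mixed $dz$-components of its fiber average are $O(\omega)$, which gives the last estimate.
\end{proof}

\subsection{Their Weyl Energy}

\begin{prop}\label{energy}
Put $w_j=16\pi^2-8\pi m_1(\theta)\ell^2$, which does not depend on $L$. Then
$$\Big|\W(g_L)-w_j-\ell^3\Big(\kappa L^2+\frac1{2\pi L}\log\frac1L\Big)\Big|\le C_0\frac{\ell^3}L+o(\ell^3).$$
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{one}
\Big|\int_{|y|\le1/2}|W(g^{(1)})|^2d\mu-16\pi^2+8\pi m'\beta'\cos2\omega\Big|\le C_0\ell^3 .
\end{equation}
The bracket in the definition of $g^{(1)}$ is $v_2+O(\rad^4)$. Here $v_2=q+\frac43m|y|\,d\tau^2$, and $q$ is the quadratic Taylor term of $g'_*$. Because $g'_*$ is conformally flat, $DW(q)=0$ on flat space. For the same reason, every term in the expansion of $W(g^{(1)})$ in powers of $\rad$ carries a factor of $u$.

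Thus the energy density of $g^{(1)}$ is the sum of three terms: the Kerr density, which is $O(u^2)$; its first variation in the direction $\eta v_2$, which is $O(u^2\rad^2)$; and a remainder $O(u^2\rad^4)$. The remainder has integral $O(\ell^3)$, and so do the first two terms over $|y|\ge1/2$. The constants here are absolute, since $g^{(1)}$ depends only on $\beta'$, $\theta$ and $\omega$.

Since $g_K$ is Bach-flat, the integral of the first variation is a boundary term at infinity. Only $q$ and the mass term of (\ref{kerr}) contribute to it. We may therefore compute it on flat space, where by (\ref{lin}) it equals
$$-2m'\beta'\int_{\RR^3}\Big\langle\nabla^2\frac1{|y|},D\ro(\eta\bar q)\Big\rangle,\qquad \bar q_{ik}=q_{ik}-q_{\tau'\tau'}\delta_{ik}.$$
The integrand is supported where $\eta$ varies. Integrating by parts as in (\ref{parts}) turns this into $-\frac{4\pi}3m'\beta'Ds(\bar q)$. The metric $\sg$ contributes $6$ to the constant $Ds(\bar q)$. The last term of $g'_*$ adds $(y_1^2+y_2^2)\sin^2\omega\,(dy^2+dy_3^2)$ to $\bar q$, which contributes $-12\sin^2\omega$. So $Ds(\bar q)=6\cos2\omega$, and (\ref{one}) follows.

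Next we compare $g_L$ with $g^{(1)}$. They agree for $|y|\le\ell^{1/3}$, and differ by $O(\ell\rad^2)$ on the rest of the neck. There the difference of their energy densities is given by the linear theory (\ref{lin}), up to an error $O(\ell\rad^2u(u+\omega))$ whose integral is $o(\ell^3)$. The linear theory also applies beyond the neck, up to $o(\ell^3)$. The cut-off of $H$ is immaterial. Indeed, $H$ has mean zero on spheres, so its cross-term with $\cot|y|$ integrates to zero on each of them, and the other terms involve only a ball of vanishing volume. Hence $\W(g_L)$ exceeds the integral in (\ref{one}) by $2\beta m^2J+o(\ell^3)$, where
$$J=\lim_{\epsilon\to0}\Big[\int_{|y|\ge\epsilon}|(\nabla^2(\eta_0U))^\circ|^2-\int_{\epsilon\le|y|\le1/2}|\nabla^2\cot|y||^2\Big].$$
The integrals are taken with respect to $\sg$, and the first is over one period.

For a $\sg$-harmonic function, Bochner's formula reads
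$$|\nabla^2U|^2=\Delta\big(\tfrac12|\nabla U|^2-U^2\big).$$
So both integrals reduce to boundary terms, apart from the region $\alpha\ge\pi/8$. By (\ref{green}), that region and the outer boundaries contribute at most $C_0/L$ in absolute value. On $|y|=\epsilon$, the spherical mean of $\frac12|\nabla U|^2-U^2$ differs from that for $\cot|y|$ by $-2U_0\cot\epsilon-U_0^2+O(\epsilon^2)$. The corresponding flux is $-8\pi U_0$ in the limit. Thus $|J+8\pi U_0|\le C_0/L$.

Finally, $m'\beta'=m_1\beta^2(1-4mU_0)$ and $\beta^2\cos2\omega=\ell^2-\phi^2$. Up to the stated error, we therefore have
$$\W(g_L)=16\pi^2-8\pi m_1(\ell^2-\phi^2)+(32\pi-16\pi)\beta m^2U_0 .$$
Now insert $\phi^2=L^2/p^2$, (\ref{kappa}), (\ref{green}), and $m=(1+o(1))\ell/8\pi$.
\end{proof}

\section{The Gluing Construction}

\subsection{Linear Estimates}

\begin{lem}\label{korn}
On both $M$ and $X$, we have $\|Z\|_1\le C\|\K Z\|_0$.
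\end{lem}
\begin{proof}
For a large fixed $R$, Lemma \ref{shell} gives the estimate on $R\ell\le\rad\le r_0$. The region $\rad\le R\ell$ converges to a compact piece of the Schwarzschild instanton or of $S^1\times\RR^3$. The conformal Killing fields of these are combinations of translations and rotations, and none is $G$-invariant. So Korn's inequality applies there. For the rest, cut $Z$ off at $\rad\approx r_0/2$ and use Proposition \ref{decomp}.
\end{proof}

Let $e_0$ be the tensor $e$, cut off so as to vanish for $|y|\le2r_0$ and be unchanged for $|y|\ge3r_0$. On $M$ we project it to a variation of $[g_L]$. Then $\|e_0\|_0$ is bounded above and below, and $\|\K^*e_0\|_0=O(\ell^{1/2})$.

\begin{lem}\label{onX}
On $X$,
$$\|h\|_2^2\le C\Lambda^2\big(\|DWh\|_0^2+\|\K\K^*h\|_0^2+\langle h,e_0\rangle^2\big).$$
If $h$ is supported in $\rad\le r_0$, the factor $\Lambda^2$ may be omitted.
\end{lem}
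\begin{proof}
We claim that any $k$ can be written as $\K Z+k'$, with $\|k'\|_0\le C\|k\|_{H^2(g_X)}$. To see this, work in the flat coordinates $(\tau,y)$ on $\rad\le r_0$. Let $\bar k$ be the mean of $k$ over $\{|\tau|\le\beta/2,\ |y|\le\ell\}$. Poincar\'e's inequality on this set, together with two applications of Hardy's inequality in $y$, gives
$$\int\rad^{-4}|k-\bar k|^2\le C\int\rad^{-2}|\nabla k|^2\le C\|k\|^2_{H^2(g_X)}.$$
Restricting to $\rad\approx r_0$, we also get $\ell|\bar k|^2\le C\|k\|^2_{H^2(g_X)}$.

The constant tensor $\bar k$ is invariant under $R_{\pi/2}$. Modulo the flat metric, it is therefore the Lie derivative of that metric along a combination of
$$y_1\partial_{y_1}+y_2\partial_{y_2},\qquad y_3\partial_{y_3},\qquad y_3\partial_\tau .$$
These fields are $G$-invariant and well defined on $\mathbb F$. Cutting off this combination at $\rad\approx r_0$ gives the required $Z$.

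Apply the claim to $h_1+h_2+c(e-e_0)$ in Proposition \ref{decomp}. We obtain
$$h=\K Z+c\,e_0+h',\qquad \|h'\|_0\le C\Lambda\|DWh\|_0+C\ell^{1/2}|c| .$$
By Lemma \ref{korn}, $\|Z\|_0\le C(\|h\|_0+|c|+\|h'\|_0)$. Pairing with $e_0$ gives
$$|c|\le C(|\langle h,e_0\rangle|+\Lambda\|DWh\|_0)+o(1)\|h\|_0 .$$
Pairing with $h$ then gives
$$\|h\|_0\le C(\Lambda\|DWh\|_0+\|\K^*h\|_0+|\langle h,e_0\rangle|).$$
Now use $\|\K^*h\|_0\le C\|\K\K^*h\|_0$ and the elliptic estimate. For the last assertion, use the corresponding part of Proposition \ref{decomp}.
\end{proof}

From now on, $\Q$ and $\mathcal L$ refer to $(M,g_L)$.

\begin{lem}\label{inner}
There are $c_1>0$ and $\delta\in(0,1/4)$ such that the following hold for large $j$.
\begin{itemize}
\item If $h$ is supported in $\rad\le r_0$, then $\Q(h)\ge2c_1\|h\|_2^2$.
\item If $(\mathcal L-c')h=k$ on $\rad\le r_0$, with $c'\le c_1$ bounded, then on $\rad\le r_0$
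$$\|\rad^{-\delta}h\|_2\le C(\|\rad^{-\delta}k\|_0+\|h\|_2).$$
\end{itemize}
\end{lem}
\begin{proof}
On $R\ell\le\rad\le r_0$, the metrics on $M$ and $X$ differ by $O(1/R)$. For large fixed $R$, Lemma \ref{onX} therefore proves the first assertion for tensors supported there. A partition of unity now gives
\begin{equation}\label{garding}
\|h\|_2^2\le C\,\Q(h)+C\|h\|^2_{H^1(\rad\le2R\ell)}
\end{equation}
for all $h$ supported in $\rad\le r_0$.

If the assertion failed, there would be a sequence with $j\to\infty$, $\|h\|_2=1$ and $\limsup\Q(h)\le0$. Since $\theta\to0$, a subsequence converges weakly to a $G$-invariant $h_\infty$ on the Schwarzschild instanton, with $\|h_\infty\|_2\le1$. By (\ref{garding}) and Rellich's lemma, $h_\infty\ne0$. The right-hand side of (\ref{garding}) is a positive quadratic form, and so is weakly lower semicontinuous. Hence $\Q(h_\infty)\le0$, contradicting Theorem \ref{sesame}.

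For the second assertion, apply the first to $\rad^{-\delta}h$, cut off near $\rad=r_0$. All derivatives of $\log\rad$ are bounded, so commuting the weight past $\mathcal L$ costs only $O(\delta)\|\rad^{-\delta}h\|_2^2$. This is absorbed for small $\delta$.
\end{proof}

Let $\eta_1=\eta(\rad/\ell^{3/4})$, extended by $1$. On its support, the metrics on $M$ and $X$ differ by $O(\ell^{1/4})$.

\begin{prop}\label{coercive}
On $M$, we have $\|h\|_2^2\le C\Lambda^2\big(\Q(h)+\langle h,e_0\rangle^2\big)$.
\end{prop}
\begin{proof}
By G\aa rding's inequality, it suffices to show that the lowest eigenvalue $c'$ of the form $\Q(h)+\langle h,e_0\rangle^2$ is at least $1/C\Lambda^2$. We may assume that $c'\le c_1$. Let $h$ be an eigenvector with $\|h\|_0=1$, so that $\|h\|_2\le C$. By Lemma \ref{inner}, its $H^2$ norm on $\rad\le2\ell^{3/4}$ is $O(\ell^{3\delta/4})$. Lemma \ref{onX}, applied to $\eta_1h$, then gives $1\le C\Lambda^2(c'+O(\ell^{\delta}))$. Since $\Lambda$ is only logarithmically large, the result follows.
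\end{proof}

\subsection{Solving up to One Obstruction}

Let $\mathcal F_L(h)=\W(g_Le^h)+\|\K\K^*h\|_0^2$, and consider the problem
\begin{equation}\label{eq}
\nabla\mathcal F_L(h)=B+2\mathcal Lh+\mathcal N(h)=c\,e_0,\qquad\langle h,e_0\rangle=0,
\end{equation}
for $h$ and $c\in\RR$. By Proposition \ref{coercive} and elliptic regularity, its linear part has an inverse $H^4\to H^8$ of norm at most $C\Lambda^2$. By (\ref{sob}), the nonlinear part satisfies
$$\|\mathcal N(h)-\mathcal N(h')\|_4\le C\ell^{-1}(\|h\|_8+\|h'\|_8)\|h-h'\|_8$$
on a ball of radius $\ell/C$. Also $\|B\|_4=O(\ell^{3/2})$, by Lemma \ref{error}. The contraction principle thus provides a smooth solution $h=h_L$, with
\begin{equation}\label{size}
\|h\|_8\le C\Lambda^2\ell^{3/2},\qquad\|h\|_{C^5}\le C\Lambda^2\ell^{1/2},\qquad\|\mathcal N(h)\|_4\le C\Lambda^4\ell^2 .
\end{equation}
Put $F(L)=\mathcal F_L(h_L)$.

\begin{lem}\label{value}
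$|F(L)-\W(g_L)|\le C_0\ell^3/L+o(\ell^3)$.
\end{lem}
\begin{proof}
By (\ref{size}) and (\ref{eq}), respectively,
$$F=\W(g_L)+\langle B,h\rangle+\Q(h)+o(\ell^3),\qquad\langle B,h\rangle+2\Q(h)=o(\ell^3).$$
So it suffices to show that $\Q(h)\le C_0\ell^3/L+o(\ell^3)$.

On $\rad\le r_0$, the norm of $\mathcal Lh$ is $O(\Lambda^4\ell^2)$. By Lemma \ref{inner}, the $H^2$ norm of $h$ on $\rad\le2\ell^{3/4}$ is therefore $o(\ell^{3/2})$. Regard $\eta_1h$ as a tensor on $X$, and let $D=\|DW(\eta_1h)\|_{L^2(X)}$. Then $D^2\le\Q(h)+o(\ell^3)$.

Decompose $\eta_1h=\K Z+c''e+h_1+h_2$ as in Proposition \ref{decomp}. Each of $Z$, $c''$ and $h_2$ has size $O(\Lambda^3\ell^{3/2})$. Each is paired in $\langle mf,\eta_1h\rangle$ with something of size $O(\ell^2)$. For $Z$ this follows from $\K^*B=0$, since $B=mf+B'$. For $c''$ it holds because the support of $f$ has volume $O(\ell)$. For $h_2$ it is the last estimate of Lemma \ref{error}. So only $h_1$ matters, and
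$$|\langle B,h\rangle|\le m\|f\|_{L^2}\|h_1\|_{L^2}+o(\ell^3)\le C_0(\ell^3/L)^{1/2}D+o(\ell^3).$$
Combining these inequalities gives the required bound on $\Q(h)$.
\end{proof}

\begin{lem}\label{crit}
The function $F$ is smooth, and if $F'(L)=0$ then $g_Le^{h_L}$ is Bach-flat.
\end{lem}
\begin{proof}
Identify the manifolds $X$ for different $L$ by rescaling $z$. Near the plug, modify this identification so that it preserves $y$ and $\tau/\beta$, and rescales the core. The variation $\dot g$ of $[g_L]$ is then bounded with all its derivatives, and equals $2e/L$ outside the unit tube. So $\langle e_0,\dot g\rangle$ is bounded away from zero. The implicit function theorem shows that $h_L$ and $F$ are smooth in $L$.

Let $\mathcal B$ be the gradient of $h\mapsto\W(g_Le^h)$ at $h=h_L$. By (\ref{eq}),
$$\mathcal B=c\,e_0-\K Y,\qquad Y=2\K^*\K\K^*h .$$
Since $\W$ is diffeomorphism invariant, $\mathcal B$ is orthogonal to the variation of $h$ generated by $Y$. By (\ref{size}) and Lemma \ref{korn}, that variation differs from $\K Y$ by $o(1)\|\K Y\|_0$. As $\|\K^*e_0\|_0=o(1)$, it follows that $\|\K Y\|_0=o(1)|c|$. Two further uses of Lemma \ref{korn} give $\|\K\K^*h\|_0=o(1)|c|$.

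Now differentiate $F(L)=\mathcal F_L(h_L)$. The variation of $h_L$ contributes $c\langle e_0,\partial_Lh_L\rangle$, which is $o(1)c$ by the constraint in (\ref{eq}). The explicit dependence of the gauge term on $L$ contributes $O(\|\K\K^*h\|_0\|h\|_2)$, which is also $o(1)c$. What remains is $\langle\mathcal B,\dot g+O(|h|)\rangle$. Thus
$$F'(L)=c\,\big(\langle e_0,\dot g\rangle+o(1)\big).$$
If this vanishes, then $c=0$, so $\K Y=0$ and $\mathcal B=0$. The gradient of $\W$ at a $G$-invariant metric is $G$-invariant, so $g_Le^{h_L}$ is critical under all variations.
\end{proof}

\subsection{The Main Theorem}

Proposition \ref{energy} and Lemma \ref{value} give the precise form of (\ref{shape}):
$$\Big|\frac{F(L)-w_j}{\ell^3}-\kappa L^2-\frac1{2\pi L}\log\frac1L\Big|\le\frac{C_0}L+o(1),$$
uniformly for $L\in[L_1,L_0]$. Because $C_0$ is absolute, we may first choose $\kappa$ so large that $F(L_0)>F(L_0/2)$ for large $j$. We may then choose $L_1<L_0/2$ so small that $F(L_1)>F(L_0/2)$ for large $j$. For each such $j$, the function $F$ attains its minimum at an interior point $L$. By Lemmas \ref{crit} and \ref{sphere},
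$$g_j=\hat g\,e^{h_L}$$
is a smooth Bach-flat metric on the standard $S^4$. Its energy is
$$\W(g_j)=F(L)=16\pi^2-(1+o(1))\,\ell^2 ,$$
which is less than $16\pi^2$ and tends to $16\pi^2$.

It remains to consider the Yamabe constant $\mathcal Y_j$ of $g_j$. Outside the unit tube, $g_j$ is $C^2$-close to $g_X$, which has scalar curvature $-6$ and volume bounded above and below. Take a test function which is $0$ on the unit tube and $1$ for $r\ge2$ and outside the tube. Its Dirichlet integral is $O(\ell)$, so $\mathcal Y_j\le-1/C$ for large $j$. If $g_j$ were conformal to an Einstein metric, that metric would be a Yamabe minimizer, and (\ref{gb}) would give $\mathcal Y_j^2/24=16\pi^2-\W(g_j)$. This is impossible for large $j$, since the right-hand side tends to zero. Discarding finitely many terms of the sequence completes the proof of Theorem \ref{able}. \hfill$\square$

\end{document}
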